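\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\mst}{\mathrm{mst}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\eps}{\varepsilon}

\title{A $0.51$-Approximation Algorithm for\\ Maximum Weight Planar Subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The maximum weight planar subgraph problem asks for a heaviest planar subgraph of an edge-weighted graph. A heaviest spanning tree gives the ratio $1/3$. C\u{a}linescu, Fernandes, Karloff, and Zelikovsky (2003) raised it to $25/72\approx0.347$ by means of triangular cacti. Even for unit weights, the best published ratio is only slightly above $4/9$.

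We give a deterministic polynomial-time algorithm with ratio $49/96-\eps$ for arbitrary nonnegative weights, and in particular with ratio $0.51$. It is a local search whose analysis resembles one that Hamada and Iwata (2026) used for linear matroid parity: the difference between two solutions is written as a nonsingular matrix and split into nonsingular blocks, each of which is a feasible exchange. Three ingredients make our analysis work for planar subgraphs: (i) a spanning tree that represents a planar subgraph linearly, with a potential that moves gradually to the true weight; (ii) a decomposition of almost all the weight of a planar graph into bounded parts with at most two poles; and (iii) a second local search that constructs exchanges of unbounded size. The last ingredient takes the ratio past $1/2$, which no algorithm producing bounded $2$-connected blocks can exceed.
\end{abstract}

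\section{Introduction}

\subsection{Background}

In the \emph{maximum weight planar subgraph} problem, we are given a graph with nonnegative edge weights and seek a planar subgraph of largest total weight. The problem arises in graph drawing, circuit layout, and facility layout. It is NP-hard~\cite{LG} and Max SNP-hard~\cite{CFFK}, already for unit weights.

A simple planar graph is a union of three forests~\cite{NW}, so a heaviest spanning forest is a $1/3$-approximation. For unit weights, C\u{a}linescu, Fernandes, Finkler, and Karloff~\cite{CFFK} obtained $4/9$ by computing a maximum triangular cactus, which is an instance of linear matroid parity. C\u{a}linescu and Uniyal~\cite{CU} improved this to $4/9+1/747$ in 2024. For arbitrary weights, C\u{a}linescu, Fernandes, Karloff, and Zelikovsky~\cite{CFKZ} obtained $1/3+1/72$, again with triangular cacti. To our knowledge, no ratio above $4/9+1/747$ has been published for either version.

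Three obstacles stand in the way of a large improvement.
\begin{enumerate}
\item Planar subgraphs do not form a matroid. It is unclear how to insert a piece of an optimal solution into a current solution, or how to pay for the edges that must leave.
\item A weighted planar graph need not fall into small pieces when a small fraction of its weight is deleted. Vertices of high degree may carry much of the weight, at many different scales.
\item Small blocks cannot beat $1/2$. Every cycle of $K_{2,m}$ contains both vertices of the small side. Hence a subgraph whose $2$-connected blocks have bounded size keeps only $m+O(1)$ of the $2m$ edges.
\end{enumerate}

Recently, Hamada and Iwata~\cite[Section~3]{HI} compared a current solution of linear matroid parity with an optimal one through a single nonsingular matrix. They grouped the terms of its Pfaffian by the partitions that the terms induce, and extracted nonsingular blocks from a suitable nonvanishing group. Each block is an augmentation that can be performed by itself, and this yields a guarantee for local search. A similar splitting into nonsingular blocks appears in the present work.

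\subsection{Techniques and Contributions}

We deal with the three obstacles as follows.
\begin{enumerate}
\item We equip a planar subgraph with a spanning tree, called its \emph{frame}, and perform exchanges on frames. The difference between two frames is a nonsingular matrix. As in \cite{HI}, grouping the terms of its expansion gives disjoint exchanges that are individually feasible. An edge whose ends are at distance $d$ in the frame is harmed by up to $d$ of these exchanges. We compensate by counting its weight with the factor $t^{d-1}$, and we raise $t$ slowly from $0$ to $1$.
\item We show that, after losing an $\eps$ fraction of its weight, a planar graph is a hierarchy of bounded parts, each attached to at most two earlier vertices. The parts determine the blocks of the matrix. This already gives the ratio $1/2-\eps$.
\item We allow an exchange to insert a bounded core together with arbitrarily many attachments. These exchanges cannot be enumerated, so we construct them by a second local search. The same splitting argument analyzes that search.
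\end{enumerate}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, there is a deterministic polynomial-time $(49/96-\eps)$-approximation algorithm for maximum weight planar subgraph. In particular, the ratio $0.51$ is achievable in polynomial time.
\end{theorem}

The exponent of the running time is a very large function of $\eps$, so the result concerns approximability and is not meant as a practical algorithm.

\subsection{Related Work}

\paragraph{Planar Subgraphs.}
Chalermsook, Schmid, and Uniyal~\cite{CSU} analyzed local search on triangular cacti. Blocks of unbounded size, combined with local improvements, were used for the maximum series-parallel subgraph problem in~\cite{SP}. Our decomposition rests on a theorem of Dvo\v{r}\'ak and Sereni~\cite{DS}.

\paragraph{Matroid Exchanges.}
Hamada and Iwata must choose their partition minimally, because it is not known beforehand. In our setting the planar decomposition prescribes the partition of the columns. The resulting splitting statement, Lemma~\ref{lem:split}, is therefore a case of the classical multiple exchange theorem~\cite{Greene,GM}, and we claim no novelty for it. Lee, Sviridenko, and Vondr\'ak~\cite{LSV} studied local search for general matroid parity.

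\paragraph{Non-Oblivious Local Search.}
Frames play the role of the witness trees for the Steiner tree problem~\cite{BGRS}. Traub and Zenklusen~\cite{TZ} combined witness trees with prices, a modified potential, and multiple exchanges, and our prices are modeled on theirs. Objectives that change with time appear in the work of Feldman~\cite{Feldman} and of Harshaw et al.~\cite{HFWK} on submodular maximization.

\subsection{Organization}

Section~\ref{sec:framework} sets up the exchange framework. Section~\ref{sec:structure} proves the decomposition of weighted planar graphs. Section~\ref{sec:search} describes the search procedure and analyzes one of its stages. Section~\ref{sec:overall} derives the ratio, and Section~\ref{sec:conclusion} lists open questions.

\section{Exchange Framework for Planar Subgraphs}\label{sec:framework}

\subsection{Notation and Problem Formulation}

Let $G=(V,E)$ be a simple graph with $n\ge2$ vertices and weights $w\colon E\to\mathbb{Q}_{\ge0}$. We identify a subgraph with its edge set. Let $\opt$ and $\mst$ be the maximum weights of a planar subgraph and of a forest, so that
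\begin{equation}\label{eq:mst}
\opt/3\le\mst\le\opt .
\end{equation}
We assume $\mst>0$. We use the standard fact that gluing two planar graphs at a single vertex, or along a common edge, gives a planar graph.

\subsection{Frames and Exchanges}

A \emph{bar} is an unordered pair of distinct vertices, whether or not it is an edge of $G$.

\begin{definition}
A \emph{patch} is a pair $(X,B)$, where $X$ is a forest of bars and $B\subseteq E$ is planar, such that the ends of every $e\in B$ are joined by a path $X[e]$ of at most three bars of $X$. Its \emph{potential} at $t\in[0,1]$ is
\[
\Phi_t(X,B)=\sum_{e\in B}t^{|X[e]|-1}w(e),
\]
where $0^0=1$. A \emph{solution} is a patch $(F,J)$ in which $F$ is a spanning tree on $V$. We call $F$ its \emph{frame}.
\end{definition}

Thus $\Phi_1(F,J)=w(J)$. For a solution $(F,J)$ and a fixed $t$, define the \emph{price} of a bar $f\in F$ by
\[
\pi(f)=\sum_{e\in J:\ f\in F[e]}t^{|F[e]|-1}w(e).
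\]
Each edge $e$ contributes to $|F[e]|$ prices, and so
\begin{equation}\label{eq:derivative}
\pi(F)=\frac{d}{dt}\bigl(t\,\Phi_t(F,J)\bigr).
\end{equation}

A set $Y\subseteq F$ is a \emph{release in $F$} for a forest $X$ if $F\setminus Y$ and $X$ are disjoint and their union is a spanning tree. In that case $|Y|=|X|$ and $F\cap X\subseteq Y$. Let $\cost(X)$ be the minimum of $\pi(Y)$ over all releases $Y$ for $X$. The greedy algorithm finds a minimizer.

\begin{lemma}\label{lem:exchange}
Let $(F,J)$ be a solution, $(X,B)$ a patch, and $Y$ a release in $F$ for $X$. Put
\[
F'=(F\setminus Y)\cup X,\qquad J'=\{e\in J\mid F[e]\cap Y=\emptyset\}\cup B .
\]
Then $(F',J')$ is a solution, and $\Phi_t(F',J')\ge\Phi_t(F,J)-\pi(Y)+\Phi_t(X,B)$.
\end{lemma}

\begin{proof}
The nontrivial components of $F\setminus Y$ and of $X$ are subtrees that partition the bars of $F'$. They can be ordered so that each one after the first meets the union of its predecessors in exactly one vertex. Every retained edge of $J$ has both ends in a component of $F\setminus Y$, and every edge of $B$ has both ends in a component of $X$. Hence $J'$ arises by gluing planar graphs at single vertices, and it is planar.

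Two of the subtrees share at most one vertex, so no retained edge belongs to $B$. Every edge of $J'$ has the same path in $F'$ as it had in $F$ or in $X$. Finally, the potential of each deleted edge is counted at least once in $\pi(Y)$.
\end{proof}

\subsection{Splitting into Nonsingular Blocks}

The next lemma turns one global comparison into disjoint exchanges.

\begin{lemma}\label{lem:split}
Let $F$ be a spanning tree, and let $X_1,\dots,X_m$ be pairwise disjoint sets of bars whose union $X$ is a forest. There are pairwise disjoint sets $Y_1,\dots,Y_m\subseteq F$ such that $Y_i$ is a release in $F$ for $X_i$, for every $i$.
\end{lemma}

\begin{proof}
Represent a bar $uv$ by the vector $\pm(\chi_u-\chi_v)\in\mathbb{Q}^V$. A list of bars is a forest without repetitions exactly when its vectors are linearly independent. The vectors of $F$ form a basis of the span of all bars.

Let $M$ be the matrix with row set $F$ and column set $X$ that expresses $X$ in this basis. Consider $X'\subseteq X$ and $Y'\subseteq F$ of equal size. The coordinates of the list consisting of $F\setminus Y'$ and $X'$ form a block triangular matrix, whose diagonal blocks are an identity matrix and $M[Y',X']$. Thus $Y'$ is a release for $X'$ if and only if $M[Y',X']$ is nonsingular.

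The columns of $M$ are independent, so $\det M[Y,X]\ne0$ for some $Y\subseteq F$. The terms of this determinant are indexed by the bijections $\sigma\colon X\to Y$. Group them by the ordered partition $(\sigma(X_1),\dots,\sigma(X_m))$. The group of a partition $(Y_1,\dots,Y_m)$ sums to the determinant of a block-diagonal matrix, namely to $\pm\prod_i\det M[Y_i,X_i]$. Some group has a nonzero sum, and all of its blocks are nonsingular.
\end{proof}

\begin{corollary}\label{cor:split}
If $F$ is the frame of a solution and $X_1,\dots,X_m$ are as above, then $\sum_i\cost(X_i)\le\pi(F)$.
\end{corollary}

\subsection{Varying the Potential}

Corollary~\ref{cor:split} will give lower bounds on $\pi(F)$ at a local optimum. By \eqref{eq:derivative}, these are bounds on a derivative, and the following lemma integrates them.

\begin{lemma}\label{lem:vary}
Let $s_j=j/N$. Let $f_{-1},f_0,\dots,f_{N-1}$ be polynomials with nonnegative coefficients such that $f_j(s_j)\ge f_{j-1}(s_j)$ for $0\le j<N$. Let $\delta_j$ be the derivative of $s\,f_j(s)$ at $s_j$. Then
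\[
\delta_j\ge f_{-1}(0)\quad(0\le j<N),\qquad\text{and}\qquad f_{N-1}(1)\ge\frac1N\sum_{j=0}^{N-1}\delta_j .
\]
\end{lemma}

\begin{proof}
The polynomials are nondecreasing on $[0,1]$, so induction gives $f_j(s_j)\ge f_{-1}(0)$. Since $\delta_j\ge f_j(s_j)$, the first assertion follows.

The function $h_j(s)=s f_j(s)$ is convex on $[0,1]$, so $h_j(s_{j+1})\ge h_j(s_j)+\delta_j/N$. We also have $h_0(s_0)=0$ and $h_j(s_j)\ge h_{j-1}(s_j)$. Chaining these inequalities gives the second assertion.
\end{proof}

\section{Decomposition of Weighted Planar Graphs}\label{sec:structure}

\subsection{Motivation and Overview}

To apply Corollary~\ref{cor:split}, we must cut an optimal solution into pieces that a search can find. The pieces cannot always be made disconnected from each other, as a heavy star shows. We therefore let each piece keep its edges to two outside vertices.

\begin{lemma}\label{lem:structure}
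For every $\eps>0$ there is an integer $r$ with the following property. Every planar graph $H$ on $V$ with nonnegative edge weights has
\begin{itemize}[nosep]
\item a spanning subgraph $H'$ with $w(H')\ge(1-\eps)w(H)$,
\item a partition of $V$ into \emph{parts} of size at most $r$, arranged in a rooted forest, and
\item for each part $K$, a set $\Pi(K)$ of \emph{poles} contained in the proper ancestors of $K$,
\end{itemize}
such that the following hold.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item The edge set of $H'$ is a disjoint union of sets $E_K$. Every edge of $E_K$ has one end in $K$ and the other in $K\cup\Pi(K)$.
\item A part without a parent, called \emph{initial}, is a single vertex and has no poles. A part $C$ with parent $K$ has one or two poles, with $\Pi(C)\subseteq K\cup\Pi(K)$ and $\Pi(C)\cap K\ne\emptyset$.
\item Each $E_K$ stays planar when we add, simultaneously, an edge between the poles of $K$ (if it has two) and an edge between the poles of every child of $K$ that has two.
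\end{enumerate}
\end{lemma}

\subsection{Construction}

We use the following known result.

\begin{proposition}[Dvo\v{r}\'ak and Sereni~\cite{DS}]\label{prop:DS}
For every positive integer $a$ there is an integer $D$ with the following property. Every planar graph $H$ admits a random vertex set $U$ such that $\Pr[v\in U]\le1/a$ for each vertex $v$, and $H-U$ always has treedepth at most $D$.
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
Apply Proposition~\ref{prop:DS} with $a\ge2/\eps$. An edge meets $U$ with probability at most $\eps$. Hence, for some outcome, deleting the edges that meet $U$ leaves a spanning subgraph $H'$ of weight at least $(1-\eps)w(H)$. A graph of treedepth at most $D$ has no path on $2^D$ vertices. Thus every path of $H'$ has at most $L=2^D$ vertices.

Fix a depth-first search forest of $H'$. Every edge of $H'$ joins a vertex to one of its ancestors. Let $D_v$ be the set of descendants of $v$, including $v$, and let $N_v$ be the set of vertices outside $D_v$ that have a neighbor in $D_v$. The set $D_v$ is connected in $H'$. The set $N_v$ consists of proper ancestors of $v$, and it contains the parent of $v$ if there is one.

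Call $v$ a \emph{top} if $|N_v|\le2$. The roots and their children are tops. For each top $v$, form a part $K$ from the vertices whose nearest top ancestor is $v$, where a vertex counts as its own ancestor. Put $\Pi(K)=N_v$. The parent of $K$ is the part containing the parent of $v$.

\emph{Sizes.} Fix a vertex $x$. If a child $c$ of $x$ is not a top, then $N_c$ contains three of the at most $L$ ancestors of $x$. No triple occurs for three different children, since contracting their sets $D_c$ would give a $K_{3,3}$ minor. Hence $x$ has at most $2\binom{L}{3}\le L^3$ children that are not tops. Every part therefore has at most $r=L^{3L}$ vertices.

\emph{Properties \textup{(D1)} and \textup{(D2)}.} Let $K$ have top $v$. Consider a vertex $x\in K$ and an ancestor $z$ of $x$. Either $z$ lies on the tree path from $v$ to $x$, so that $z\in K$, or $z\notin D_v$. In the latter case, $z\in\Pi(K)$ whenever $z$ has a neighbor in $D_v$. Assigning each edge to the part of its lower end now gives (D1). Taking $x$ to be the parent of the top of $C$, and $z$ a pole of $C$, gives (D2).

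\emph{Property \textup{(D3)}.} For each child of $K$ with two poles and top $c$, contract $D_c$ into one of these poles. This creates an edge between them. If $K$ has two poles, contract the tree path between them to a single edge. The inner vertices of that path lie outside $D_v\cup\Pi(K)$, so the contractions do not interfere with each other. The graph in (D3) is thus a minor of $H'$.
\end{proof}

\section{Search Procedure}\label{sec:search}

\subsection{Technical Outline}

Fix $\eps>0$ and the integer $r$ of Lemma~\ref{lem:structure}. For the analysis, apply that lemma to an optimal solution. Let $I$ be the weight of the edges of $H'$ inside parts, and let $2p$ be the weight of the edges between parts and their poles. Then
\begin{equation}\label{eq:W}
W:=2p+I=w(H')\ge(1-\eps)\opt .
\end{equation}

We first explain what bounded exchanges achieve. Join each noninitial part to its heavier pole by a star of bars. These stars form a forest, and the resulting patches have total potential at least $p+tI$. If none of them improves the current solution, then Corollary~\ref{cor:split} gives $\pi(F)\ge p+tI$. Integration over $t$ gives $p+I/2=W/2$.

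Starting from a heaviest forest also ensures $\pi(F)\ge W/3$. This improves the bound for small $t$, unless the edges to poles carry at least two thirds of $W$. In the remaining case we need the edges to the second poles. A part can keep them if it is inserted together with its parent. A parent may have arbitrarily many children, and this is the reason for the second local search.

\subsection{Algorithm Description}

The algorithm uses an integer $N$ divisible by $8$ and the quantities
\[
\eta=\frac{\mst}{Nn^2},\qquad \tau=\frac14+\frac1{2N}.
\]
In the following definitions, a solution $(F,J)$ and a value $t$ are fixed, and $\pi$ denotes their prices.

\paragraph{Cores.}
A \emph{core} consists of a vertex $x$, a nonempty set $K\subseteq V\setminus\{x\}$ with $|K|\le r$, a set $B_0\subseteq E$ of edges inside $K\cup\{x\}$, and a set $\Sigma$ of pairs from $K\cup\{x\}$, called \emph{slots}. We require that $B_0\cup\Sigma$ be planar. The star of the core is $X_0=\{xv\mid v\in K\}$.

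\paragraph{Attachments.}
An \emph{attachment} $A$ to this core consists of an ordered pair $(a,b)$ with $ab\in\Sigma$, a set $S\subseteq V\setminus(K\cup\{x\})$ with $|S|\le r$, and a set $B_A\subseteq E$. Every edge of $B_A$ has one end in $S$ and the other in $S\cup\{a,b\}$. We require that $B_A\cup\{ab\}$ be planar. The star of $A$ is $X_A=\{av\mid v\in S\}$. With $d\in\{1,2\}$ denoting the distance between $a$ and $b$ in $X_0$, define
\begin{align*}
\ell_A&=w(\text{edges of $B_A$ at $a$})+t^{d}\,w(\text{edges of $B_A$ at $b$}),\\
m_A&=t\,w(\text{edges of $B_A$ inside $S$}).
\end{align*}

\paragraph{Fillings.}
A \emph{filling} $Z$ of the core consists of a family of attachments and a set $F_0\subseteq F$, such that $X_0$, $F_0$, and the stars of the attachments partition a spanning tree $T_Z$. Put
\[
\ell(Z)=\pi(F_0)+\sum_A\ell_A,\qquad m(Z)=\sum_A m_A,\qquad \Psi_s(Z)=\ell(Z)+s\,m(Z),
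\]
and
\[
\gain(Z)=\Phi_t(X_0,B_0)+\Psi_1(Z)-\pi(F).
\]
\emph{Applying} $Z$ means performing the exchange of Lemma~\ref{lem:exchange} with
\begin{equation}\label{eq:apply}
X=X_0\cup\bigcup_AX_A,\qquad B=B_0\cup\bigcup_AB_A,\qquad Y=F\setminus F_0 .
\end{equation}

\paragraph{Inner Moves.}
An \emph{inner move} changes a filling $Z$ as follows. Choose either a new attachment or a single bar of $F$, and let $X'$ be its set of bars. Choose a release $Y'$ in $T_Z$ for $X'$ with $Y'\cap X_0=\emptyset$. Delete from $F_0$ the bars in $Y'$. For each bar $av\in Y'$ of the star of an attachment, delete $v$ and its edges from that attachment. Finally, add the new attachment to the family, or the single bar to $F_0$. The result is again a filling.

\medskip
The algorithm consists of the following two procedures.

\medskip\noindent\textbf{Procedure} \textsf{Fill}(core).
\begin{enumerate}[nosep]
\item Start with no attachments and $F_0=F\setminus Y$, where $Y$ is a cheapest release in $F$ for $X_0$.
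\item For $s=0,1/N,\dots,(N-1)/N$: while some inner move increases $\Psi_s$ by more than $\eta$, perform it.
\item Return the filling.
\end{enumerate}

\medskip\noindent\textbf{Procedure} \textsf{PlanarSubgraph}.
\begin{enumerate}[nosep]
\item Let $J$ be a heaviest forest of $G$, and let $F$ be a spanning tree of bars containing $J$.
\item For $t=0,1/N,\dots,(N-1)/N$ (\emph{stage} $t$): while \textsf{Fill} returns a filling of gain more than $\eta$ for some core, apply that filling and recompute the prices.
\item Return $J$.
\end{enumerate}

\subsection{Validity}

\begin{lemma}\label{lem:valid}
For every filling $Z$, the pair $(X,B)$ in \eqref{eq:apply} is a patch. Applying $Z$ yields a solution and increases $\Phi_t$ by at least $\gain(Z)$.
\end{lemma}

\begin{proof}
The sets $S$ of the attachments are pairwise disjoint. Indeed, a common vertex would have two bars to the connected star $X_0$, giving a cycle or a repeated bar in $T_Z$.

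Start with the planar graph $B_0\cup\Sigma$, and glue each $B_A\cup\{ab\}$ to it along the slot $ab$. The result is planar and contains $B$.

In $X$, the ends of an edge of $B_A$ are at distance $1$ if the edge is at $a$, at distance $d+1\le3$ if it is at $b$, and at distance $2$ otherwise. Hence $(X,B)$ is a patch, with
\[
\Phi_t(X,B)=\Phi_t(X_0,B_0)+\sum_A(\ell_A+m_A).
\]
The set $F\setminus F_0$ is a release for $X$, of price $\pi(F)-\pi(F_0)$. Lemma~\ref{lem:exchange} completes the proof.
\end{proof}

\subsection{Quality of a Filling}

\begin{lemma}\label{lem:fill}
Let $Z$ be the filling returned by \textup{\textsf{Fill}} for a core.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\gain(Z)\ge\Phi_t(X_0,B_0)-\cost(X_0)$.
\item Let $\mathcal A$ be any family of attachments to the core with pairwise disjoint sets $S$, and let $X^+=X_0\cup\bigcup_{A\in\mathcal A}X_A$. Then
\[
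2\gain(Z)\ge2\Phi_t(X_0,B_0)+\sum_{A\in\mathcal A}\bigl(\ell_A+(1-\tau)m_A\bigr)-\cost(X_0)-\cost(X^+)-n\eta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z_{-1}$ be the starting filling, and let $Z_j$ be the filling at the end of the iteration with $s=s_j=j/N$. Lemma~\ref{lem:vary} applies to $f_j(s)=\Psi_s(Z_j)$. Here $\delta_j=\ell(Z_j)+2s_jm(Z_j)$, and the lemma gives
\begin{equation}\label{eq:inner1}
\delta_j\ge\pi(F)-\cost(X_0),\qquad \Psi_1(Z)\ge\frac1N\sum_{j=0}^{N-1}\delta_j .
\end{equation}
This proves (i).

For (ii), note that $X^+$ is a tree. Complete $\mathcal A$ to a filling $Z^*$ by means of a cheapest release in $F$ for $X^+$. Then
\[
\ell(Z^*)=\pi(F)-\cost(X^+)+\sum_{A\in\mathcal A}\ell_A,\qquad m(Z^*)=\sum_{A\in\mathcal A}m_A .
\]

Fix $j$, and assign a \emph{charge} to each bar of $T_{Z_j}\setminus X_0$. A bar $f\in F_0$ has charge $\pi(f)$. A bar $av$ in the star of an attachment $A$ has charge equal to the total contribution of the edges of $B_A$ at $v$ to $\ell_A+s_jm_A$. Deleting a set of bars in an inner move decreases $\Psi_{s_j}$ by at most their total charge. An edge inside a set $S$ is charged twice, and every other contribution is charged once. The charges therefore sum to $\delta_j$.

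Partition $T_{Z^*}$ into $X_0$, the stars of the members of $\mathcal A$, and the remaining single bars. Apply Lemma~\ref{lem:split} to this partition and the tree $T_{Z_j}$. Since $X_0\subseteq T_{Z_j}$, the release for $X_0$ is $X_0$ itself. The other releases avoid $X_0$, so they define at most $n$ inner moves for $Z_j$.

None of these moves increases $\Psi_{s_j}$ by more than $\eta$. The values they add sum to $\Psi_{s_j}(Z^*)$, and their releases are disjoint. Consequently,
\begin{equation}\label{eq:inner2}
\delta_j\ge\ell(Z^*)+s_j\,m(Z^*)-n\eta .
\end{equation}

Use the first inequality of \eqref{eq:inner1} for $j<N/2$, and \eqref{eq:inner2} for $j\ge N/2$. The average of $s_j$ over $N/2\le j<N$ is $3/4-1/(2N)=1-\tau$. Hence
\[
2\Psi_1(Z)\ge\pi(F)-\cost(X_0)+\ell(Z^*)+(1-\tau)m(Z^*)-n\eta,
\]
which is (ii).
\end{proof}

\subsection{Lower Bound on the Total Price}

We now compare the solution at the end of a stage with the decomposition of the optimum.

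\begin{lemma}\label{lem:price}
At the end of stage $t$,
\begin{equation}\label{eq:price1}
\pi(F)\ge p+tI-\frac{\opt}{N}.
\end{equation}
If $t\ge1/2$, then also
\begin{equation}\label{eq:price2}
\pi(F)\ge p+tI+\frac16(tp-\tau I)-\frac{\opt}{N}.
\end{equation}
\end{lemma}

\begin{proof}
All sums below range over noninitial parts. For each such part $K$, choose one of its poles as its \emph{anchor} $x_K$, and put $X_K=\{x_Kv\mid v\in K\}$. Every vertex of a noninitial part receives exactly one bar to an ancestor part. The stars $X_K$ are therefore disjoint, and their union is a forest.

Let $a_K$, $b_K$, and $i_K$ be the weights of the edges of $E_K$ that go to the anchor, go to the other pole, and lie inside $K$, respectively. If there is no other pole, then $b_K=0$. The number $p_K=(a_K+b_K)/2$ does not depend on the anchor. We have $\sum_Kp_K=p$ and $\sum_Ki_K=I$.

If a part $C$ has two poles, then its parent $K$ is noninitial by (D2). Call $C$ \emph{eligible} if it has two poles and both lie in $K\cup\{x_K\}$. In that case let $d_C$ be their distance in $X_K$.

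\begin{claim}\label{claim:main}
For every choice of anchors and every set $\mathcal H$ of eligible parts,
\[
\pi(F)\ge\sum_K(a_K+t\,i_K)+\frac13\sum_{C\in\mathcal H}\bigl(t^{d_C}b_C-\tau t\,i_C\bigr)-\frac{\opt}{N}.
\]
\end{claim}

\begin{proof}
Let $\mathcal H_K$ be the set of children of $K$ in $\mathcal H$. Form a core from $x_K$, $K$, and the edges of $E_K$ inside $K\cup\{x_K\}$, with the slots $\Pi(C)$ for $C\in\mathcal H_K$. It is a valid core by (D3), and its potential is $c_K=a_K+t\,i_K$.

Each $C\in\mathcal H_K$ gives an attachment with vertex set $C$, edge set $E_C$, and star $X_C$. It is valid by (D3) applied to $C$, and its values are
\[
\ell_C=a_C+t^{d_C}b_C,\qquad m_C=t\,i_C .
\]
Put $X_K^+=X_K\cup\bigcup_{C\in\mathcal H_K}X_C$. The stage has ended, so the filling returned for this core has gain at most $\eta$. Lemma~\ref{lem:fill} yields
\begin{align}
c_K&\le\cost(X_K)+\eta,\label{eq:plain}\\
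2c_K+\sum_{C\in\mathcal H_K}\bigl(c_C+t^{d_C}b_C-\tau t\,i_C\bigr)&\le\cost(X_K)+\cost(X_K^+)+(n+2)\eta.\label{eq:family}
\end{align}

Sum \eqref{eq:family} over all $K$, and add \eqref{eq:plain} for all $K\notin\mathcal H$. The left side becomes
\[
3\sum_Kc_K+\sum_{C\in\mathcal H}\bigl(t^{d_C}b_C-\tau t\,i_C\bigr).
\]
The cost terms on the right side belong to three families of sets:
\begin{itemize}[nosep]
\item $X_K$ for all $K$;
\item $X_K^+$ for $K$ of even depth, together with $X_K$ for $K\notin\mathcal H$ of odd depth;
\item $X_K^+$ for $K$ of odd depth, together with $X_K$ for $K\notin\mathcal H$ of even depth.
\end{itemize}
Each family consists of pairwise disjoint subsets of the forest $\bigcup_KX_K$. By Corollary~\ref{cor:split}, each contributes at most $\pi(F)$. The error terms sum to at most $n(n+3)\eta\le3n^2\eta\le3\opt/N$. Dividing by three proves the claim.
\end{proof}

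Choose the anchors independently and uniformly at random. If $K$ has two poles, then $\mathbb E[a_K]=\mathbb E[b_K]=p_K$. If it has one, then $a_K=2p_K$. Taking expectations in Claim~\ref{claim:main} with $\mathcal H=\emptyset$ gives \eqref{eq:price1}.

Now let $t\ge1/2$. We choose $\mathcal H$ at random, so that the event $C\in\mathcal H$ is independent of the anchor of $C$. It suffices to show that each part $C$ contributes at least
\begin{equation}\label{eq:perpart}
p_C+t\,i_C+\tfrac16(tp_C-\tau i_C)
\end{equation}
in expectation to the sums in Claim~\ref{claim:main}. Let $K$ be the parent of $C$. By (D2), there are three cases.

\emph{Case 1: $C$ has one pole.} Then $C\notin\mathcal H$, and its contribution $2p_C+t\,i_C$ is at least \eqref{eq:perpart}.

\emph{Case 2: both poles of $C$ lie in $K$.} Then $C$ is always eligible, with $d_C=2$. Include it in $\mathcal H$ independently with probability $1/(2t)\le1$. Its expected contribution is
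\[
p_C+t\,i_C+\frac13\cdot\frac1{2t}\bigl(t^2p_C-\tau t\,i_C\bigr),
\]
which equals \eqref{eq:perpart}.

\emph{Case 3: one pole of $C$ lies in $K$, and the other is a pole of $K$.} Then $C$ is eligible exactly when the latter pole is $x_K$, and in that event $d_C=1$. If $K$ has two poles, include $C$ whenever it is eligible. If $K$ has one pole, include $C$ according to an independent fair coin. In both situations $C\in\mathcal H$ with probability $1/2$. Its expected contribution is
\[
p_C+t\,i_C+\tfrac16(tp_C-\tau t\,i_C),
\]
which is at least \eqref{eq:perpart}. This proves \eqref{eq:price2}.
\end{proof}

\subsection{Implementation Details}

\begin{lemma}\label{lem:time}
For fixed $r$ and $N$, \textup{\textsf{PlanarSubgraph}} runs in polynomial time.
\end{lemma}

\begin{proof}
There are $n^{O(r)}$ cores, and there are $n^{O(r)}$ inner moves for any filling. All of them can be enumerated and evaluated in polynomial time.

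We always have $0\le\Phi_t(F,J)\le\opt\le3\mst$. By Lemma~\ref{lem:valid}, a stage therefore applies at most $3Nn^2$ fillings.

For a filling $Z$, we have $\pi(F_0)\le\pi(F)\le3\opt$. Its attachments together form a planar subgraph, so $0\le\Psi_s(Z)\le4\opt\le12\mst$. Hence \textsf{Fill} performs at most $12Nn^2$ moves for each value of $s$.

All prices and potentials are sums of input weights multiplied by rationals from a fixed finite set. Their bit lengths are polynomial.
\end{proof}

\section{Overall Approximation Ratio}\label{sec:overall}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The output is planar by Lemma~\ref{lem:valid}, and the running time is polynomial by Lemma~\ref{lem:time}.

Let $(F_{-1},J_{-1})$ be the starting solution, and let $(F_j,J_j)$ be the solution at the end of stage $t_j=j/N$. Apply Lemma~\ref{lem:vary} to $f_j(t)=\Phi_t(F_j,J_j)$. By \eqref{eq:derivative}, $\delta_j$ is the total price at the end of stage $t_j$. Since $f_{-1}(0)=\mst$, the output $J$ satisfies
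\[
w(J)\ge\frac1N\sum_{j=0}^{N-1}\delta_j,\qquad\text{and}\qquad \delta_j\ge\mst\ge\frac W3\quad\text{for all } j.
\]

Use $\delta_j\ge W/3$ for $j<N/8$, inequality \eqref{eq:price1} for $N/8\le j<N/2$, and inequality \eqref{eq:price2} for $j\ge N/2$. We have
\[
\frac1N\sum_{j=N/8}^{N-1}t_j=\frac{63}{128}-\frac7{16N},\qquad
\frac1N\sum_{j=N/2}^{N-1}t_j=\frac38-\frac1{4N}.
\]
Together with $W=2p+I\le\opt$, this gives
\begin{align*}
w(J)&\ge\frac W{24}+\frac78p+\Bigl(\frac{63}{128}-\frac7{16N}\Bigr)I+\frac p{16}-\frac I{48}-\frac{p+I}{24N}-\frac{\opt}N\\
&\ge\frac{49}{48}\,p+\frac{197}{384}\,I-\frac{2\opt}N\\
&\ge\frac{49}{96}\,W-\frac{2\opt}N .
\end{align*}
By \eqref{eq:W}, the ratio is at least $\frac{49}{96}(1-\eps)-\frac2N$. This is at least $49/96-\eps$ once $N\ge5/\eps$. For $\eps=1/4000$ and $N=8000$, it exceeds $0.51$.
\end{proof}

\begin{remark}\label{rem:degree}
Suppose that some optimal solution has maximum degree at most a fixed $\Delta$. Then the components of $H'$ have bounded size, since they have bounded degree and no long paths. Increase $r$ to this size, and regard each nontrivial component as a core with an arbitrary center and no slots. These cores have total potential at least $tW$. Lemma~\ref{lem:fill}(i) and Corollary~\ref{cor:split} give $\pi(F)\ge tW-n\eta$. The ratio then approaches $\int_0^1\max\{1/3,t\}\,dt=5/9$ as $\eps\to0$ and $N\to\infty$.
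\end{remark}

\section{Conclusion}\label{sec:conclusion}

We have obtained a deterministic $0.51$-approximation for maximum weight planar subgraph. The analysis represents planar subgraphs by frames and splits the difference between two frames into nonsingular blocks. It does so once for the choice of cores and again for the choice of attachments.

The constant $49/96$ is not optimized. The gap between it and the ratio $5/9$ of Remark~\ref{rem:degree} comes from parts with two poles, and it would be interesting to reach $5/9$ in general.

Our blocks are prescribed by the optimal solution alone. The minimal-partition argument of~\cite{HI} also takes the structure of the current solution into account. It may therefore yield better ratios when the exchanges are kept small. A related question is whether the ratio $1/2$ can be reached in time bounded by a polynomial of moderate degree.

\begin{thebibliography}{99}
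\bibitem{BGRS} J.~Byrka, F.~Grandoni, T.~Rothvo{\ss}, and L.~Sanit\`a. Steiner tree approximation via iterative randomized rounding. \emph{J. ACM} 60, 2013.
\bibitem{CFFK} G.~C\u{a}linescu, C.~G. Fernandes, U.~Finkler, and H.~Karloff. A better approximation algorithm for finding planar subgraphs. \emph{J. Algorithms} 27, 1998.
\bibitem{CFKZ} G.~C\u{a}linescu, C.~G. Fernandes, H.~Karloff, and A.~Zelikovsky. A new approximation algorithm for finding heavy planar subgraphs. \emph{Algorithmica} 36, 2003.
\bibitem{SP} G.~C\u{a}linescu, C.~G. Fernandes, H.~Kaul, and A.~Zelikovsky. Maximum series-parallel subgraph. \emph{Algorithmica} 63, 2012.
\bibitem{CU} G.~C\u{a}linescu and S.~Uniyal. Local optimization algorithms for maximum planar subgraph. In \emph{Proc. ESA}, 2024.
\bibitem{CSU} P.~Chalermsook, A.~Schmid, and S.~Uniyal. A tight extremal bound on the Lov\'asz cactus number in planar graphs. In \emph{Proc. STACS}, 2019.
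\bibitem{DS} Z.~Dvo\v{r}\'ak and J.-S. Sereni. On fractional fragility rates of graph classes. \emph{Electron. J. Combin.} 27(4), 2020.
\bibitem{Feldman} M.~Feldman. Guess free maximization of submodular and linear sums. \emph{Algorithmica} 83, 2021.
\bibitem{Greene} C.~Greene. A multiple exchange property for bases. \emph{Proc. Amer. Math. Soc.} 39, 1973.
\bibitem{GM} C.~Greene and T.~L. Magnanti. Some abstract pivot algorithms. \emph{SIAM J. Appl. Math.} 29, 1975.
\bibitem{HI} K.~Hamada and S.~Iwata. A shortest augmenting path algorithm for linear matroid parity. arXiv:2610.03030, 2026.
\bibitem{HFWK} C.~Harshaw, M.~Feldman, J.~Ward, and A.~Karbasi. Submodular maximization beyond non-negativity: Guarantees, fast algorithms, and applications. In \emph{Proc. ICML}, 2019.
\bibitem{LSV} J.~Lee, M.~Sviridenko, and J.~Vondr\'ak. Matroid matching: The power of local search. \emph{SIAM J. Comput.} 42, 2013.
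\bibitem{LG} P.~C. Liu and R.~C. Geldmacher. On the deletion of nonplanar edges of a graph. In \emph{Proc. 10th Southeastern Conference on Combinatorics, Graph Theory, and Computing}, 1979.
\bibitem{NW} C.~St.~J.~A. Nash-Williams. Decomposition of finite graphs into forests. \emph{J. London Math. Soc.} 39, 1964.
\bibitem{TZ} V.~Traub and R.~Zenklusen. Local search for weighted tree augmentation and Steiner tree. In \emph{Proc. SODA}, 2022.
\end{thebibliography}

\end{document}
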